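\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\D{\mathbb{D}}
\def\M{\mathcal{M}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\I{\mathcal{I}}
\def\RR{\mathcal{R}}
\def\LL{\mathcal{L}}
\def\eps{\epsilon}
\def\wt{\widetilde}
\def\Tr{\operatorname{Tr}}
\def\sym{\mathrm{s}}

\begin{document}

\title{Large deviations for eigenvalues of random matrices with i.i.d.\ non-Gaussian entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a large deviation principle, with speed $n^2$ and an explicit rate function, for the eigenvalues in any fixed disk of a real $n\times n$ matrix with i.i.d.\ entries whose density is even and sufficiently close to the Gaussian one. We compute the exponential rate of the probability that all eigenvalues are real, and we prove the analogous principle for Wigner matrices.
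\end{abstract}

\section{Introduction}

Let $X_n=n^{-1/2}(\xi_{ij})_{i,j\le n}$, where the $\xi_{ij}$ are i.i.d.\ real random variables with law $\mu$, and let $z_1,\dots,z_n$ be the zeros of the random polynomial
\[ P_n(z)=\det(z-X_n). \]
If $\mu$ is centered with finite variance, the empirical measure $L_n=\frac1n\sum_i\delta_{z_i}$ converges to the uniform measure on a disk; see \cite{TV} for this result and its history.

This paper concerns the probability that $L_n$ is close to some other measure. For Gaussian entries, Ben Arous and Zeitouni \cite{BAZ} proved a large deviation principle (LDP) with speed $n^2$, following the work of Ben Arous and Guionnet \cite{BAG} on symmetric matrices. Polynomials with Gaussian coefficients were treated in \cite{ZZ}. Ghosh and Zeitouni \cite{GhZ} pointed out that a non-Gaussian theory was missing for both matrices and polynomials. They proved an LDP for polynomials with exponential coefficients, and Butez and Zeitouni \cite{BZ} then covered a wide class of densities.

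The matrix problem is of a different nature. A bounded change in the density of $n$ coefficients changes probabilities by a factor $e^{O(n)}$, which is invisible at speed $n^2$. For a matrix the factor is $e^{O(n^2)}$, so any perturbation of the entry law may change the rate function. It also destroys the orthogonal invariance behind the formula for the joint law of the eigenvalues. For Wigner matrices there are concentration bounds at speed $n^2$ \cite{GuZ}, and LDPs at slower speeds when the entries have heavy tails \cite{BC} or are sparse \cite{Au}. There are also large deviation results for extreme eigenvalues \cite{GH,CDG,Han}. To our knowledge, the literature contains no LDP with speed $n^2$ for the spectrum of a matrix with i.i.d.\ non-Gaussian entries, symmetric or not. See \cite{Au,Gu} for discussions of this problem.

We prove such a principle for all even densities near the Gaussian one. The deviation need not be small, and no regularity is required of the target measure.

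Write $\M_1(E)$ for the probability measures on $E$ with the weak topology, $H(\cdot|\cdot)$ for relative entropy, and $\gamma$ for the standard Gaussian law on $\R$.

\begin{definition}
For $0<\eps\le 1/2$, let $\F_\eps$ be the set of probability measures $\mu(dx)=e^{f(x)}\gamma(dx)$ such that $f\in C^2(\R)$ is even, $\sup|f''|\le\eps$, and $f(x)/x^2\to0$ as $x\to\infty$.
\end{definition}

For example, $\F_\eps$ contains the convolution of $\gamma$ with any symmetric law on $[-\sqrt\eps,\sqrt\eps]$.

For $\nu\in\M_1(\C)$ let $M(\nu)=\int|z|^2d\nu$. If $M(\nu)<\infty$ and $\nu$ is invariant under conjugation, put
\[ a=\int z\,d\nu,\quad m=\int|z-a|^2d\nu,\quad t=\int(z-a)^2d\nu,\quad
\Sigma(\nu)=\iint\log|z-w|\,d\nu(z)d\nu(w). \]
The numbers $a,m,t$ are real, and $|t|\le m$.

\begin{definition}
For $|t|<s$, let
\[ J(s,t)=\frac12\inf\Big\{H(\rho\,|\,\mu\otimes\mu):\ \rho\in\M_1(\R^2),\ \int x^2d\rho=\int y^2d\rho=s,\ \int xy\,d\rho=t\Big\}. \]
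For $\nu$ as above, let
\[ I(\nu)=\frac{a^2}2-\frac12\Sigma(\nu)-\frac18+\inf_{s>m}\Big\{J(s,t)+\frac14\log\frac{s^2-t^2}{2(s-m)}\Big\}, \]
and set $I(\nu)=\infty$ for all other $\nu\in\M_1(\C)$.
\end{definition}

Let $\D_R=\{|z|\le R\}$, and let $\pi_R\nu$ be the image of $\nu$ under the nearest point projection onto $\D_R$. Thus $\pi_RL_n$ records every eigenvalue in the disk and the argument of every eigenvalue outside it. Our main result is the following.

\begin{theorem}\label{ldp}
There is an absolute constant $c_0>0$ with the following property. Let $R\ge1$, and let $\mu\in\F_\eps$ with $\eps\le c_0R^{-2}$. Then $\pi_RL_n$ satisfies the LDP in $\M_1(\D_R)$ with speed $n^2$ and rate function
$I_R(\nu)=\inf\{I(\nu'):\pi_R\nu'=\nu\}$. That is:
\begin{itemize}
\item[(i)] $I_R$ takes values in $[0,\infty]$ and has compact level sets.
\item[(ii)] For open $O\subset\M_1(\D_R)$,
\[ \liminf_{n\to\infty}\frac1{n^2}\log\P(\pi_RL_n\in O)\ge-\inf_OI_R. \]
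\item[(iii)] For closed $F\subset\M_1(\D_R)$,
\[ \limsup_{n\to\infty}\frac1{n^2}\log\P(\pi_RL_n\in F)\le-\inf_FI_R. \]
\end{itemize}
\end{theorem}

Note that $I_R(\nu)=I(\nu)$ if $\nu$ does not charge the circle $|z|=R$. In contrast with \cite{BZ}, the rate function depends on $\mu$. However, it differs from the Gaussian one only by a function of the two numbers $m$ and $t$. We prove this at the level of the joint density of the eigenvalues, uniformly over all configurations in the disk (Proposition \ref{density}).

This uniformity gives access to the event $\RR_n$ that all eigenvalues are real. The corresponding question for polynomials, due to Wenbo Li, motivated \cite{GhZ}. For Gaussian matrices, Edelman \cite{Ed} showed that $\P(\RR_n)=2^{-n(n-1)/4}$.

\begin{theorem}\label{real}
If $\mu\in\F_{c_0}$, then
\[ \lim_{n\to\infty}\frac1{n^2}\log\P(\RR_n)=-I_*,\qquad
I_*=\min_{0<t<s}\Big\{J(s,t)+\frac14\log\frac{s+t}{2t}\Big\}. \]
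The minimizer $(s_*,t_*)$ is unique. Conditioned on $\RR_n$, the measure $L_n$ converges in probability to the centered semicircle law of variance $t_*$. Moreover, $I_*<\frac14\log2$ unless $\mu=\gamma$.
\end{theorem}

Thus every non-Gaussian law in the class makes a real spectrum exponentially more likely than the Gaussian law does.

Finally, let $L_n^\sym$ be the empirical spectral measure of the symmetric matrix with entries $\xi_{ij}/\sqrt n$ for $i<j$ and $\sqrt{2/n}\,\xi_{ii}$ on the diagonal. For $\nu\in\M_1(\R)$ with $M(\nu)<\infty$ and $\Sigma(\nu)>-\infty$, let
\[ I^\sym(\nu)=\frac{a^2}4-\frac12\Sigma(\nu)-\frac18+\frac14\log m+\frac12\inf\Big\{H(\rho|\mu):\int x^2d\rho=m\Big\}, \]
and set $I^\sym(\nu)=\infty$ otherwise.

\begin{theorem}\label{wigner}
\begin{itemize}
\item[(a)] Under the assumptions of Theorem \ref{ldp}, $\pi_RL_n^\sym$ satisfies the LDP in $\M_1([-R,R])$ with speed $n^2$ and good rate function $\nu\mapsto\inf\{I^\sym(\nu'):\pi_R\nu'=\nu\}$.
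\item[(b)] If $\mu\in\F_{c_0}$ and $\mu\ne\gamma$, then $L_n^\sym$ does not satisfy the LDP in $\M_1(\R)$ with rate function $I^\sym$.
\end{itemize}
\end{theorem}

Part (b) shows that some relation between $R$ and $\eps$ is necessary for the formula in (a). Our results are perturbative in $\mu$ and do not cover, for instance, Rademacher or exponential entries. Whether an LDP with some rate function holds without the projection $\pi_R$ remains open.

\medskip\noindent
{\bf History and credits:} Cugliandolo, Kurchan, Parisi and Ritort \cite{CKPR} argued, by a high temperature expansion, that a quartic matrix model with $\pm1$ entries has the same free energy as its spherical counterpart. This anticipates the idea that entries and spectrum interact only through second moments. The use of curvature to study matrix integrals at weak coupling appears in \cite{CGM}, for potentials that are traces of polynomials. Removing one interaction to find a marginal is the cavity method \cite{MPV}. Deriving a central limit theorem from a small Hessian is the idea of Chatterjee's second order Poincar\'e inequalities \cite{Ch}.

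\section{Preliminaries}

For real matrices we write $\tau=\frac1n\Tr$ and $\langle A,B\rangle=\Tr AB^\top$. The Hilbert--Schmidt, operator and trace norms are $|A|$, $\|A\|$ and $\|A\|_1$. We put
\[ s(A)=\tau(AA^\top)-\tau(A)^2,\qquad t(A)=\tau(A^2)-\tau(A)^2,\qquad d_K(A)=\min_{\|B\|\le K}|A-B|. \]
Thus $|t(A)|\le s(A)$, and $d_K(A)^2=\sum_i(\sigma_i-K)_+^2$, where the $\sigma_i$ are the singular values of $A$. Unless stated otherwise, $C$ and $c$ are positive absolute constants. We decrease $c_0$ finitely many times.

\subsection{The Gaussian ensembles}\label{sec-gauss}

Write $\P_\gamma$ for the model with $\mu=\gamma$. Under $\P_\gamma$, the measure $L_n$ satisfies the LDP with speed $n^2$ and good rate function
\[ I_\gamma=\tfrac12M-\tfrac12\Sigma-\tfrac38 \]
on conjugation invariant measures \cite{BAZ}. The same holds for $L_n^\sym$ with $I_\gamma^\sym=\frac14M-\frac12\Sigma-\frac38$, whose unique minimizer is the standard semicircle law \cite{BAG}. Both functions are infinite where $M=\infty$.

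On $\RR_n$, the Gaussian eigenvalues have density proportional to $\prod_{i<j}|z_i-z_j|\,e^{-n\sum z_i^2/2}$, with total mass $2^{-n(n-1)/4}$ \cite{Ed}. By \cite{BAG}, the measures $\P_\gamma(\RR_n,\,L_n\in\cdot)$ therefore satisfy the large deviation bounds in $\M_1(\R)$ with rate $I_\gamma$, whose minimum on $\M_1(\R)$ is $\frac14\log2$.

We also use the real Schur decomposition from \cite{Ed}. Condition on the spectrum, and suppose that it has $l$ non-real pairs $u_j\pm iy_j$, with $y_j>0$. Then $X_n$ is distributed as $O(B+T)O^\top$, with independent factors as follows.
\begin{itemize}
\item $O$ is Haar distributed on the orthogonal group.
\item $B$ is block diagonal. Its blocks are the real eigenvalues and the matrices $\left(\begin{smallmatrix}u_j&b_j\\-c_j&u_j\end{smallmatrix}\right)$, where $b_j\ge c_j>0$ and $b_jc_j=y_j^2$. With $\delta_j=b_j-c_j$, the variables $\sqrt n\,\delta_j$ are independent, with densities proportional to $w(w^2+4ny_j^2)^{-1/2}e^{-w^2/2}$ on $w>0$.
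\item $T$ has independent $N(0,1/n)$ entries in the $N=\binom n2-l$ positions above the blocks, and is zero elsewhere.
\end{itemize}
In particular,
\begin{equation}\label{schur}
|X_n|^2=\sum_i|z_i|^2+\sum_j\delta_j^2+|T|^2.
\end{equation}

Call a real function $\Phi$ on $\{M<\infty\}$ \emph{admissible} if $|\Phi|-M/16$ is bounded above, and if $\limsup|\Phi(\nu_k)-\Phi(\nu)|\le\ell/16$ whenever $\nu_k\to\nu$ weakly and $M(\nu_k)\to M(\nu)+\ell<\infty$.

\begin{lemma}\label{laplace}
If $\Phi$ is admissible, then $I_\gamma-\Phi$ has compact level sets, and $I_\gamma-\Phi-M/16$ is bounded below. For every Borel set $\Gamma$, all limit points of
\[ \frac1{n^2}\log\E_\gamma\big[1_{L_n\in\Gamma}\,e^{n^2\Phi(L_n)}\big] \]
lie between $-\inf_{\Gamma^\circ}(I_\gamma-\Phi)$ and $-\inf_{\overline\Gamma}(I_\gamma-\Phi)$. The same holds in $\M_1(\R)$ when the factor $1_{\RR_n}$ is inserted, and also for $L_n^\sym$ and $I_\gamma^\sym$.
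\end{lemma}

\begin{proof}
Let $\kappa=1/4$, or $\kappa=1/8$ in the symmetric case. Let $\P'$ be the Gaussian model with doubled variances. By scaling, its rate function is $I'=I_\gamma-\kappa M+\frac14\log2$. The density of the law of the spectrum under $\P_\gamma$ with respect to its law under $\P'$ is at most
\begin{equation}\label{double}
\exp\big(n^2(\tfrac14\log2-\kappa M(L_n))+O(n)\big).
\end{equation}
In the symmetric case this is immediate. Otherwise, use $d\P_\gamma/d\P'=2^{n^2/2}e^{-n|X_n|^2/4}$ and \eqref{schur}, and integrate out $T$, which contributes $2^{-N/2}$.

The function $\Phi-\kappa M$, extended by $-\infty$ to $\{M=\infty\}$, is upper semicontinuous and at most a constant minus $M/16$. This gives the first two claims. With Varadhan's lemma \cite[Section 4.3]{DZ} under $\P'$, it also gives the upper bound.

For the lower bound, fix $\nu$ with $I_\gamma(\nu)<\infty$ and $\eta>0$. Let $\mathcal B$ be a small closed ball about $\nu$. By \eqref{double} and the lower semicontinuity of $I'$, the event $\{L_n\in\mathcal B,\ M(L_n)\ge M(\nu)+\eta\}$ has probability at most $e^{-n^2(I_\gamma(\nu)+\kappa\eta/2)}$ for large $n$. The Gaussian lower bound thus gives
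\begin{equation}\label{w2}
\P_\gamma\big(L_n\in\mathcal B,\ M(L_n)<M(\nu)+\eta\big)\ge e^{-n^2(I_\gamma(\nu)+o(1))}.
\end{equation}
On this event, $\Phi(L_n)$ is as close as we wish to $\Phi(\nu)$ if $\eta$ and $\mathcal B$ are small. The argument is the same in all three cases.
\end{proof}

\subsection{The joint distribution of eigenvalues}

Let $f\in C^2(\R)$ be even with $|f''|\le\eps$. For $|t|\le s$, let $\gamma_{s,t}$ be the centered Gaussian law on $\R^2$ with covariance $\left(\begin{smallmatrix}s&t\\t&s\end{smallmatrix}\right)$. Define
\begin{equation}\label{defg}
g(s,t)=\frac12\sup_\rho\Big\{\int(f(x)+f(y))\,d\rho-H(\rho|\gamma_{s,t})\Big\},
\end{equation}
where $\rho$ ranges over the laws with the same matrix of second moments as $\gamma_{s,t}$.

\begin{lemma}\label{lip}
We have $|g(s,t)-g(s',t')|\le\frac\eps2(|s-s'|+|t-t'|)$.
\end{lemma}

\begin{proof}
Write $(x,y)=(pw_1+qw_2,\,pw_1-qw_2)/\sqrt2$, with $p^2=s+t$ and $q^2=s-t$. In \eqref{defg} we may optimize over laws of $w$ with $\E ww^\top=\mathrm{Id}$, the entropy being taken relative to $\gamma\otimes\gamma$. (If $p$ or $q$ vanishes, take the unused coordinate to be an independent Gaussian.) For fixed $w$, the function $f(x)+f(y)$ is even in $p$, and its second derivative in $p$ is bounded by $\eps w_1^2$. It is therefore $\eps w_1^2/2$-Lipschitz in $p^2$. The same argument applies to $q^2$.
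\end{proof}

Our main tool is the evaluation of the orbital integral
\[ G_n(A)=\frac1{n^2}\log\int_{SO(n)}\exp\Big(\sum_{i\ne j}f\big(\sqrt n\,(UAU^\top)_{ij}\big)\Big)\,dU, \]
where $dU$ is the Haar probability measure.

\begin{theorem}\label{orbit}
Let $f\in C^2(\R)$ be even with $|f''|\le\eps$, and let $K>0$ satisfy $4\eps K^2\le10^{-4}$. There is a sequence $\eta_n\to0$ such that, for every real $n\times n$ matrix $A$,
\[ \big|G_n(A)-g(s(A),t(A))\big|\le C\eps\,\frac{d_K(A)^2}n+\eta_n. \]
\end{theorem}

Now let $\mu=e^f\gamma\in\F_\eps$. Define
\[ \chi(v)=\tfrac14(2v-1-\log2v),\qquad \Psi(\nu)=\sup_{v>0}\{g(m+v,t)-\chi(v)\}, \]
where $m$ and $t$ are the moments of $\nu$. If $|t|<s$ and $\rho$ is as in \eqref{defg}, then
\[ H(\rho|\mu\otimes\mu)=H(\rho|\gamma_{s,t})+H(\gamma_{s,t}|\gamma\otimes\gamma)-\int(f(x)+f(y))\,d\rho. \]
Hence
\begin{equation}\label{Jg}
J(s,t)=\tfrac12(s-1)-\tfrac14\log(s^2-t^2)-g(s,t),\qquad I=I_\gamma-\Psi,
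\end{equation}
where the second identity follows from the first with $s=m+v$. Finally, put
\[ \Delta(\nu)=\int(|z|-20R)_+^2\,d\nu. \]

\begin{proposition}\label{density}
Under the assumptions of Theorem \ref{ldp}, the law of the spectrum of $X_n$ has a density $Z_n$ with respect to its law under $\P_\gamma$, and
\[ \Big|\frac1{n^2}\log Z_n-\Psi(L_n)\Big|\le C_1\eps\,\Delta(L_n)+\eta_n\big(1+M(L_n)\big). \]
Here $C_1$ is an absolute constant, and $\eta_n\to0$ does not depend on the spectrum.
\end{proposition}

\subsection{Plan of the proof}

Section \ref{sec-rate} deduces Theorem \ref{ldp} from Proposition \ref{density}. Sections \ref{sec-conc} and \ref{sec-clt} study the Gibbs measure on $SO(n)$ associated with $G_n(A)$. We first show that it is concentrated. We then show that a pair of entries becomes Gaussian when its own two terms are removed from the exponent. Section \ref{sec-proofs} proves Theorem \ref{orbit} and Proposition \ref{density}. Sections \ref{sec-real} and \ref{sec-sym} prove Theorems \ref{real} and \ref{wigner}.

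\section{Properties of the rate function}\label{sec-rate}

We work under the assumptions of Theorem \ref{ldp}, and set $I^\pm=I\pm C_1\eps\Delta$.

\subsection{Compactness of level sets}

Suppose that $\nu_k\to\nu$ weakly and $M(\nu_k)\to M(\nu)+\ell<\infty$. Then the means converge, and in the limit each of $m$, $t$ and $\Delta$ changes by at most $\ell$. By Lemma \ref{lip}, the functions $\Psi\pm(C_1\eps\Delta+\eta M)$ are admissible for small $\eta\ge0$, and so is $\Psi$. Lemma \ref{laplace} shows that $I$ and $I^\pm$ have compact level sets, and that $I^--M/16$ is bounded below. Since $\pi_R$ is continuous, $I_R$ has compact level sets.

\subsection{Removing large eigenvalues}

\begin{lemma}\label{outlier}
Let $I(\nu)<\infty$ and $b=\int_{|z|>20R}|z|^2d\nu$. There is a measure $\nu'\in\M_1(\D_{20R})$ with $\pi_R\nu'=\pi_R\nu$ and
\[ I^+(\nu')=I(\nu')\le I^-(\nu)-b/10. \]
If $\nu$ is supported on $\R$, so is $\nu'$.
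\end{lemma}

\begin{proof}
Write $\nu=\nu_0+\nu_1$, where $\nu_1$ is the restriction to $\{|z|>20R\}$, and let $p$ be the mass of $\nu_1$. Obtain $\nu_1'$ from $\nu_1$ by replacing $z$ with $rz/|z|$, where $r$ is uniform on $[R,2R]$. Put $\nu'=\nu_0+\nu_1'$. Then $\pi_R\nu'=\pi_R\nu$ and $M(\nu')\le M(\nu)-0.99\,b$.

The logarithmic potential of the uniform law on a segment of length $R\ge1$ is everywhere at least $\log(R/2)-1\ge-2$. Hence $\Sigma(\nu')\ge\Sigma(\nu_0)-4p$. From $|z-w|\le2\max(|z|,|w|)$ we get $\Sigma(\nu)\le\Sigma(\nu_0)+2\int\log(2|z|)\,d\nu_1$. Therefore
\[ \Sigma(\nu)-\Sigma(\nu')\le\int\big(2\log(2|z|)+4\big)\,d\nu_1\le b/20. \]
It follows that $I_\gamma(\nu')\le I_\gamma(\nu)-b/5$. The same bound holds for $I^\sym_\gamma$ on $\M_1(\R)$.

The means $a,a'$ of $\nu,\nu'$ differ by at most $b_1=\int|z|\,d\nu_1$. Since $|a'|\le20R$, $20Rb_1\le b$ and $b_1^2\le b$, we have $|a^2-a'^2|\le3b$. Thus $m$ and $t$ change by at most $Cb$, and $\Psi$ changes by at most $C\eps b$. Since $\Delta(\nu)\le b$ and $\Delta(\nu')=0$, the lemma follows.
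\end{proof}

\subsection{The upper and lower bounds}

\begin{proof}[Proof of Theorem \ref{ldp}]
Combine Proposition \ref{density} with Lemma \ref{laplace}, applied to $\Phi=\Psi\pm(C_1\eps\Delta+\eta M)$, and let $\eta\to0$. In the upper bound, this last step uses that $I^--M/16$ is bounded below. We obtain, for every Borel set $\Gamma\subset\M_1(\C)$,
\begin{equation}\label{bounds}
-\inf_{\Gamma^\circ}I^+\le\liminf_{n\to\infty}\frac{\log\P(L_n\in\Gamma)}{n^2}
\le\limsup_{n\to\infty}\frac{\log\P(L_n\in\Gamma)}{n^2}\le-\inf_{\overline\Gamma}I^-.
\end{equation}
By Lemma \ref{outlier}, the functions $I^-\le I\le I^+$ have the same infimum on each fiber of $\pi_R$. Applying \eqref{bounds} to the preimages of $O$ and $F$ gives (ii) and (iii). The bound (ii) for the whole space gives $I_R\ge0$, which completes (i).
\end{proof}

\section{Concentration on an orbit}\label{sec-conc}

In this section and the next, $n\ge8$, $\|A\|\le K$ and $\eps K^2\le10^{-4}$. The function $f$ is even with $|f''|\le\eps$, so that $|f'(x)|\le\eps|x|$. Fix a set $\I$ of off-diagonal positions. For $U\in SO(n)$, put
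\[ X=UAU^\top,\qquad x=\sqrt n\,X,\qquad V(U)=\sum_{e\in\I}f(x_e),\qquad F_e=n^{-1/2}f'(x_e)1_{e\in\I}. \]
Let $Q$ be the probability measure proportional to $e^VdU$, and let $\N=\{U:\|F\|\le40\eps K\}$.

For an antisymmetric matrix $\Omega$, let
\[ \partial_\Omega w(U)=\frac d{dr}\Big|_{r=0}w\big(e^{r\Omega/\sqrt n}U\big). \]
Fix an orthonormal basis $(\Omega_i)$ of the antisymmetric matrices, and write $\partial_i=\partial_{\Omega_i}$ and $\nabla w=\sum_i(\partial_iw)\Omega_i$. Lipschitz constants refer to the corresponding Riemannian metric. We have
\begin{equation}\label{dx}
\partial_\Omega x=[\Omega,X],\quad
\partial_{\Omega'}\partial_\Omega x=\frac{[\Omega,[\Omega',X]]}{\sqrt n},\quad
\partial_{\Omega''}\partial_{\Omega'}\partial_\Omega x=\frac{[\Omega,[\Omega',[\Omega'',X]]]}n .
\end{equation}
For unit $\Omega,\Omega',\Omega''$, the $k$-fold commutator here has Hilbert--Schmidt norm at most $2^kK$. For $k\ge2$, the same bound holds for its trace norm.

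The Hessian of $V$ involves $\|F\|$, which can be of order $\sqrt n$, so the Bakry--\'Emery criterion does not apply to $Q$. We apply it instead to a majorant of $V$ that agrees with $V$ on $\N$.

\begin{proposition}\label{conc}
There is a probability measure $\wt Q$ on $SO(n)$ that satisfies \eqref{herbst} and \eqref{moments} of the Appendix, under which $x_e$ is centered for every off-diagonal $e$, and such that
\[ \wt Q(\N^\complement)\le e^{-n},\qquad Q\le2\wt Q,\qquad \wt Q\le Q\ \text{ on }\N. \]
Consequently, for smooth $w$ and $p\ge2$,
\begin{equation}\label{poinc}
\|w-\E_Qw\|_{L^p(Q)}\le C\sqrt p\,\big(\|\nabla w\|_{L^p(Q)}+e^{-n/p}\sup|\nabla w|\big).
\end{equation}
\end{proposition}

\begin{proof}
Call a measure sign invariant if it is preserved by $U\mapsto DU$ for all diagonal $D\in SO(n)$. Under such a measure the off-diagonal $x_e$ are centered, and $\E F=0$ because $f'$ is odd.

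We claim that a sign invariant probability measure satisfying \eqref{herbst} gives $\N^\complement$ mass at most $e^{-n}$. For unit vectors $u$ and $v$, the function $u^\top Fv$ is centered and $2\eps K/\sqrt n$-Lipschitz. It therefore exceeds $20\eps K$ with probability at most $e^{-25n/4}$. The norm $\|F\|$ is at most twice the maximum of $u^\top Fv$ over $u,v$ in a $1/4$-net of the sphere with at most $9^n$ points. The claim follows from $81^ne^{-25n/4}\le e^{-n}$. Applied to Haar measure, it shows that $\N$ is not empty.

Let $U'\in\N$, with associated matrices $X'$ and $F'$. Since $|X|=|X'|$, Taylor's formula gives
\begin{align*}
V(U)&\le V(U')+n\langle F',X-X'\rangle+\frac{\eps n}2|X-X'|^2\\
&=V(U')+n\langle F'-\eps X',X-X'\rangle=:h_{U'}(U).
\end{align*}
For a unit $\Omega$, and at every $U$,
\[ \partial_\Omega^2h_{U'}=\langle F'-\eps X',[\Omega,[\Omega,X]]\rangle\le41\eps K\cdot4K\le\tfrac1{16}. \]
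Put $\wt V=\inf_{U'\in\N}h_{U'}$, and let $\wt Q$ be proportional to $e^{\wt V}dU$. Then $\wt V\ge V$, with equality on $\N$, and $\wt Q$ is sign invariant.

The function $\wt V$ is a uniform limit of functions $-\beta^{-1}\log\sum_{j\le k}e^{-\beta h_{U_j}}$ with $U_j\in\N$ and $\beta>0$. For such a function, $\partial_\Omega^2$ is a weighted average of the $\partial_\Omega^2h_{U_j}$ minus $\beta$ times a variance, so it is at most $1/16$. By Theorem \ref{BE}, $\wt Q$ satisfies \eqref{herbst} and \eqref{moments}. The claim gives $\wt Q(\N^\complement)\le e^{-n}$, and hence
\[ (1-e^{-n})\int e^{\wt V}dU\le\int e^VdU\le\int e^{\wt V}dU. \]
Both comparisons between $Q$ and $\wt Q$ follow. Finally, the left side of \eqref{poinc} is at most $4\|w-\E_{\wt Q}w\|_{L^p(\wt Q)}$. Apply \eqref{moments}, and split the resulting integral between $\N$ and $\N^\complement$.
\end{proof}

\section{The law of a pair of entries}\label{sec-clt}

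\begin{proposition}\label{clt}
Assume in addition that $f$ is smooth, with $f'''$ bounded. Let $\I$ consist of all off-diagonal positions except $(1,2)$ and $(2,1)$. For any sequence of matrices with $\|A_n\|\le K$, every limit point of the law of $(x_{12},x_{21})$ under $Q$ is a centered Gaussian law, possibly degenerate.
\end{proposition}

\begin{proof}
Fix $W=\alpha x_{12}+\beta x_{21}$ with $|\alpha|+|\beta|\le1$. By sign invariance, $\E_QW=0$. By Proposition \ref{conc}, $W$ has uniformly sub-Gaussian tails. The operator
\[ \LL=\sum_i\big(\partial_i^2+(\partial_iV)\partial_i\big) \]
satisfies $\E_Q[w\LL u]=-\E_Q\langle\nabla w,\nabla u\rangle$, and it generates a Markov semigroup preserving $Q$. Fix $r_0>0$ and put $u_r=e^{r\LL}W$ for $0\le r\le r_0$. We will show that the Hessian of $u_r$ remains small. In this proof, $C$ may depend on $f$, $K$ and $r_0$.

\medskip\noindent{\bf Step 1: Equations for the derivatives.}
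Write $\|\nabla^2w\|$ for the operator norm of the matrix $(\partial_i\partial_jw)$. By \eqref{dx},
\begin{equation}\label{entry}
|\nabla x_e|\le2K,\qquad\|\nabla^2x_e\|\le4K/\sqrt n,
\end{equation}
and the same bounds hold for $W$. The chain rule and \eqref{dx} give, for unit $\Omega,\Omega',\Omega''$,
\begin{equation}\label{dV}
|\partial_{\Omega'}\partial_\Omega V|\le C(1+\|F\|),\qquad
|\partial_{\Omega''}\partial_{\Omega'}\partial_\Omega V|\le C\max_{e\in\I}|\partial_{\Omega'}x_e|+\frac{C(1+\|F\|)}{\sqrt n}.
\end{equation}
Indeed, the terms containing $f'$ pair $F$ with a commutator of bounded trace norm, and those containing $f''$ are bounded by Cauchy--Schwarz. The only other term is $\sum_{e\in\I}f'''(x_e)\,\partial_\Omega x_e\,\partial_{\Omega'}x_e\,\partial_{\Omega''}x_e$, which produces the maximum.

We have $[\partial_i,\partial_j]=\sum_kc_{ijk}\partial_k$ with totally antisymmetric constants $c_{ijk}$. Therefore $\partial_i$ commutes with $\sum_j\partial_j^2$, and $\sum_j(\partial_jV)[\partial_i,\partial_j]u=-\sum_j([\partial_i,\partial_j]V)\partial_ju$. This gives
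\[ \partial_i\LL u=\LL\partial_iu+\sum_j(\partial_j\partial_iV)\partial_ju. \]
Applying this identity twice, we obtain
\begin{align}
(\tfrac d{dr}-\LL)\,\partial_iu_r&=\sum_j(\partial_j\partial_iV)\partial_ju_r,\label{first}\\
(\tfrac d{dr}-\LL)\,\partial_k\partial_iu_r&=\sum_j\big[(\partial_j\partial_kV)\partial_j\partial_iu_r+(\partial_j\partial_iV)\partial_k\partial_ju_r+(\partial_k\partial_j\partial_iV)\partial_ju_r\big].\label{second}
\end{align}
Put $\Gamma_e(r)=\langle\nabla u_r,\nabla x_e\rangle$. By \eqref{dV}, the right side of \eqref{first} has Euclidean norm at most $C(1+\|F\|)|\nabla u_r|$. The right side of \eqref{second} has operator norm at most
\begin{equation}\label{source}
C(1+\|F\|)\big(\|\nabla^2u_r\|+n^{-1/2}|\nabla u_r|\big)+C\max_{e\in\I}|\Gamma_e(r)|.
\end{equation}

\medskip\noindent{\bf Step 2: The Hessian is small.}
By Jensen's inequality, the semigroup contracts $L^p(Q)$ norms, $1\le p\le\infty$, of functions with values in any finite dimensional normed space. We always have $\|F\|\le|F|\le\eps K\sqrt n$. Duhamel's formula and Gronwall's inequality with $p=\infty$ thus give the crude bound
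\begin{equation}\label{crude}
\sup_U\big(|\nabla u_r|+\|\nabla^2u_r\|\big)\le e^{C\sqrt n},\qquad r\le r_0.
\end{equation}

Now take $p=\log n$, and write $\|\cdot\|_p$ for the norm of $L^p(Q)$. Since $e^{C\sqrt n-n/p}=O(1/n)$, the bound \eqref{crude} makes the contribution of $\N^\complement$ to each estimate below $O(1/n)$. The same is true of the last term in \eqref{poinc}. On $\N$ we have $\|F\|\le C$. Hence \eqref{first} and Gronwall's inequality give $\|\nabla u_r\|_p\le C$.

Let $h(r)$ be the $L^p(Q)$ norm of $\|\nabla^2u_r\|$. Left multiplication by an even permutation matrix fixing the indices $1$ and $2$ is an isometry of $SO(n)$. It preserves $V$ and $W$, and so it preserves $u_r$. The law of $\Gamma_e(r)$ is therefore constant along the orbit of $e$ under these permutations. For $e\in\I$, this orbit has at least $n-2$ elements. This is where we use that $(1,2)$ and $(2,1)$ were removed. Since
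\[ \sum_e\Gamma_e(r)^2=\big|[\nabla u_r,X]\big|^2\le4K^2|\nabla u_r|^2, \]
we get $|\E_Q\Gamma_e(r)|\le Cn^{-1/2}$ for $e\in\I$. By \eqref{entry},
\begin{equation}\label{gradgamma}
|\nabla\Gamma_e(r)|\le C\big(\|\nabla^2u_r\|+n^{-1/2}|\nabla u_r|\big)\qquad\text{for every }e.
\end{equation}
As $n^{2/p}$ is bounded, \eqref{poinc} yields
\[ \Big\|\max_{e\in\I}|\Gamma_e(r)|\Big\|_p\le n^{2/p}\max_{e\in\I}\|\Gamma_e(r)\|_p\le C\sqrt p\,\big(h(r)+n^{-1/2}\big). \]
Inserting this into \eqref{second} and \eqref{source}, we find
\[ h(r)\le C\sqrt{p/n}+C\sqrt p\int_0^rh(r')\,dr'. \]
Consequently,
\begin{equation}\label{small}
\sup_{r\le r_0}h(r)\le C\sqrt{\frac{\log n}n}\;e^{C\sqrt{\log n}}\longrightarrow0.
\end{equation}

\medskip\noindent{\bf Step 3: The characteristic function.}
Let $S=\int_0^{r_0}\langle\nabla u_r,\nabla W\rangle\,dr$. By \eqref{gradgamma}, \eqref{small} and \eqref{poinc}, the variance of $S$ tends to zero. Since $W-u_{r_0}=-\int_0^{r_0}\LL u_r\,dr$, integration by parts gives
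\[ \E_Q\big[(W-u_{r_0})e^{i\theta W}\big]=i\theta\,\E_Q\big[Se^{i\theta W}\big],\qquad\E_QS=\E_Q[(W-u_{r_0})W]. \]
The function $u_r$ is centered. By \eqref{poinc} with $p=2$ and \eqref{crude},
\[ \frac d{dr}\E_Qu_r^2=-2\E_Q|\nabla u_r|^2\le-c\,\E_Qu_r^2+o(1), \]
with $c$ absolute. Thus $\E_Qu_{r_0}^2\le e^{-cr_0}\E_QW^2+o(1)$.

Let $n\to\infty$ and then $r_0\to\infty$. The function $\phi_n(\theta)=\E_Qe^{i\theta W}$ then satisfies
\[ \phi_n'(\theta)+\theta\,(\E_QW^2)\,\phi_n(\theta)\longrightarrow0 \]
locally uniformly. Hence every limit law of $W$ is a centered Gaussian. As $\alpha$ and $\beta$ were arbitrary, the proposition follows.
\end{proof}

\section{Proofs of Theorem \ref{orbit} and Proposition \ref{density}}\label{sec-proofs}

\subsection{The orbital integral}

\begin{proof}[Proof of Theorem \ref{orbit}]
\noindent{\bf Step 1: Bounded matrices.}
We show that $G_n(A)-g(s(A),t(A))\to0$ uniformly over $\|A\|\le2K$. Sections \ref{sec-conc} and \ref{sec-clt} apply with $2K$ in place of $K$. Convolving $f$ with a smooth even probability density on $[-\delta,\delta]$ changes $f$, $G_n$ and $g$ by at most $\eps\delta^2$. We may therefore assume that $f$ is smooth and $f'''$ is bounded. By compactness and Lemma \ref{lip}, it suffices to consider a sequence with $(s(A_n),t(A_n))\to(s,t)$.

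For $\lambda\in[0,1]$, let $Q_\lambda$ be the measure of Section \ref{sec-conc} for the function $\lambda f$, with $\I$ the set of all off-diagonal positions. Let $Q_\lambda^\circ$ be the measure with $(1,2)$ and $(2,1)$ removed. Then $dQ_\lambda/dQ_\lambda^\circ$ is proportional to $e^{\lambda(f(x_{12})+f(x_{21}))}$. By Proposition \ref{conc}, \eqref{herbst} and \eqref{entry},
\[ Q_\lambda^\circ(|x_e|>r)\le4e^{-r^2/(256K^2)} \]
for off-diagonal $e$. Since $|f(x)-f(0)|\le\eps x^2/2$ and $4\eps K^2\le10^{-4}$, the density, even after multiplication by $1+x_{12}^2+x_{21}^2$, is uniformly integrable. By Proposition \ref{clt}, every limit point of the law of $(x_{12},x_{21})$ under $Q_\lambda$ has the form
\begin{equation}\label{tilt}
\rho_\lambda(dx,dy)\ \propto\ e^{\lambda(f(x)+f(y))}\,\gamma'(dx,dy),
\end{equation}
where $\gamma'$ is a centered Gaussian law. Integrals of continuous functions of quadratic growth converge along the same subsequence.

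The second moments of $\rho_\lambda$ are determined by $A_n$. Indeed, $Q_\lambda$ is invariant under even permutations, so $X_{ii}$ has mean $\tau(A_n)$. Its variance is $O(1/n)$ by \eqref{poinc}. Taking expectations in
\[ \sum_{i\ne j}x_{ij}^2=n^2\tau(A_nA_n^\top)-n\sum_iX_{ii}^2,\qquad
\sum_{i\ne j}x_{ij}x_{ji}=n^2\tau(A_n^2)-n\sum_iX_{ii}^2 \]
shows that $\rho_\lambda$ has the second moments of $\gamma_{s,t}$.

In particular, $\gamma'$ and $\gamma_{s,t}$ are supported on the same linear subspace. On that subspace, $\log(d\gamma'/d\gamma_{s,t})$ is a quadratic form plus a constant. For every $\rho$ with these second moments, \eqref{tilt} therefore gives
\[ \lambda\int(f(x)+f(y))\,d\rho-H(\rho|\gamma_{s,t})=\mathrm{const}-H(\rho|\rho_\lambda). \]
So $\rho_\lambda$ is the unique maximizer in \eqref{defg} for $\lambda f$, and the whole sequence of laws converges to it.

Write $G_n^\lambda$ and $g^\lambda$ for $G_n(A_n)$ and $g(s,t)$ with $f$ replaced by $\lambda f$. Both vanish at $\lambda=0$. We have
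\[ \frac d{d\lambda}G_n^\lambda=\frac{n-1}{2n}\,\E_{Q_\lambda}[f(x_{12})+f(x_{21})]\longrightarrow\frac12\int(f(x)+f(y))\,d\rho_\lambda, \]
and the left side is uniformly bounded. The limit is a subgradient of the finite convex function $\lambda\mapsto g^\lambda$. Integrating over $[0,1]$ gives $G_n(A_n)\to g(s,t)$.

\medskip\noindent{\bf Step 2: General matrices.}
Write $A=A_0+A_1$, where $A_0$ is obtained by replacing each singular value $\sigma_i$ with $\min(\sigma_i,2K)$. Then
\begin{equation}\label{excess}
K\|A_1\|_1+|A_1|^2=\sum_{\sigma_i>2K}(\sigma_i-2K)(\sigma_i-K)\le d_K(A)^2.
\end{equation}
It follows that $|s(A)-s(A_0)|+|t(A)-t(A_0)|\le Cd_K(A)^2/n$. By Lemma \ref{lip} and Step 1, it remains to compare $G_n(A)$ with $G_n(A_0)$.

Let $Q$, $F$ and $\N$ be associated with $A_0$, the bound $2K$, and all off-diagonal positions. Put $Y=d_{80\eps K}(F)$. By Taylor's formula, the exponents in $G_n(A)$ and $G_n(A_0)$ differ by at most
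\[ n|\langle F,UA_1U^\top\rangle|+\tfrac12\eps n|A_1|^2\le C\eps n\,d_K(A)^2+n|A_1|Y. \]
The function $Y$ vanishes on $\N$ and is $4\eps K/\sqrt n$-Lipschitz. By Proposition \ref{conc}, $\E_Q\exp(cnY^2/(\eps K)^2)\le C$. Hence
\[ \E_Qe^{n|A_1|Y}\le C\exp\big(C\eps^2K^2n|A_1|^2\big)\le C\exp\big(C\eps n\,d_K(A)^2\big). \]
This gives the upper bound on $G_n(A)-G_n(A_0)$. The lower bound follows by restricting the integral to $\N$, as $Q(\N)\ge1/2$.
\end{proof}

\subsection{Integrating over the triangular part}

\begin{proof}[Proof of Proposition \ref{density}]
The density is
\[ Z_n=\E_\gamma\Big[\exp\sum_{i,j}f\big(\sqrt n(X_n)_{ij}\big)\ \Big|\ z_1,\dots,z_n\Big]. \]
Below, $\eta_n$ denotes sequences tending to zero that do not depend on the spectrum. Since $f(x)=o(x^2)$, we have $|f(x)|\le\eta_n(n+x^2)$ for all $x$. The diagonal terms thus satisfy
\begin{equation}\label{diag}
\sum_i\big|f\big(\sqrt n(X_n)_{ii}\big)\big|\le\eta_nn^2\big(1+\tau(X_nX_n^\top)\big).
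\end{equation}

Use the decomposition of Section \ref{sec-gauss}. Put $A=B+T$, $v=|T|^2/n$ and $q=\sum_j\delta_j^2/n$, and let $m$ and $t$ be the moments of $L_n$. By \eqref{schur}, $s(A)=m+v+q$, while $t(A)=t$. Let $B_0$ be the normal matrix obtained from $B$ by replacing $b_j$ and $c_j$ with $y_j$. As $c_j\le y_j\le b_j$, we have $|B-B_0|^2\le nq$. Since $d_{20R}(B_0)^2=n\Delta(L_n)$,
\[ d_{40R}(A)^2\le3\big(n\Delta(L_n)+nq+d_{20}(T)^2\big). \]
The quantities $s$, $t$ and $d_K$ are invariant under orthogonal conjugation. We may therefore average over $O$ by Theorem \ref{orbit}, with $K=40R$. Together with Lemma \ref{lip} and \eqref{diag}, this gives $Z_n=\E e^{n^2Y}$, where $Y$ is a function of $(\delta_j)$ and $T$ satisfying
\begin{equation}\label{Y}
|Y-g(m+v,t)|\le C\eps\Big(\Delta(L_n)+q+\frac{d_{20}(T)^2}n\Big)+\eta_n\big(1+M(L_n)+v+q\big).
\end{equation}

Write $T=\sqrt v\,T_1$. The variables $q$, $v$ and $T_1$ are independent, and we consider them in turn.

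The density of $\sqrt n\,\delta_j$ is at most $C(1+w)e^{-w^2/2}$, whatever the value of $y_j$. Hence $\E e^{n^2q/4}\le C^n$, and $q\le C/n$ with probability at least $1/2$.

The variable $n^2v$ is chi-squared with $N=n^2/2+O(n)$ degrees of freedom. By Stirling's formula, $v$ has density $\exp(-n^2\chi(v)+O(n)(1+|\log v|))$. The functions $v\mapsto g(m+v,t)$ are all $\eps/2$-Lipschitz, and the supremum defining $\Psi$ is attained within $C\eps$ of $1/2$. Laplace's method thus gives, uniformly in $m$ and $t$,
\begin{equation}\label{vint}
\E\big[e^{n^2g(m+v,t)}1_{v\le4}\big]=e^{n^2(\Psi(L_n)+o(1))}.
\end{equation}
Also, $\E e^{n^2v/4}=2^{N/2}$, so that $\E[e^{n^2v/8}1_{v>4}]\le1$.

The matrix $T_1$ is uniform on a sphere of radius $\sqrt n$ in $\R^N$. Since $T$ is a conditional expectation of a full Gaussian matrix, $\E\|T\|\le2$. As $v\to1/2$ in probability, $d_{20}(2T_1)=0$ with probability at least $1/2$ for large $n$. Concentration on the sphere then gives
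\[ \E\exp\big(cn\,d_{20}(2T_1)^2\big)\le C. \]
On $\{v\le4\}$ we have $d_{20}(T)\le d_{20}(2T_1)$.

For the lower bound on $Z_n$, restrict the expectation to $\{q\le C/n,\ d_{20}(2T_1)=0,\ v\le4\}$ and use \eqref{Y} and \eqref{vint}. For the upper bound on $\{v\le4\}$, use \eqref{vint} and the exponential moments of $q$ and $d_{20}(2T_1)^2$; these apply because $\eps$ is small. On $\{v>4\}$, use instead $d_{20}(T)^2\le nv$ and
\[ g(m+v,t)\le g(m+\tfrac12,t)+\eps v\le\Psi(L_n)+\eps v. \]
The total coefficient of $v$ in the resulting bound for $Y$ is below $1/8$, so this region contributes no more than the claimed bound.
\end{proof}

\section{Conditioning on all eigenvalues being real}\label{sec-real}

\begin{proof}[Proof of Theorem \ref{real}]
Take $R=1$. Proposition \ref{density} and Lemma \ref{laplace} give \eqref{bounds} for the measures $\P(\RR_n,\,L_n\in\cdot)$ on $\M_1(\R)$. By Lemma \ref{outlier}, the functions $I^-$, $I$ and $I^+$ have the same minimum on $\M_1(\R)$, and every minimizer of $I^-$ there minimizes $I$. Hence $n^{-2}\log\P(\RR_n)\to-\min_{\M_1(\R)}I$. Since $I^-$ has compact level sets, the conditional law of $L_n$ concentrates near the set of minimizers of $I$.

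On $\M_1(\R)$ we have $m=t$. Among laws of variance $t>0$, the energy $\Sigma$ is maximized exactly by the semicircle laws, with value $\frac12\log t-\frac14$. This follows by scaling from the uniqueness of the minimizer of $I_\gamma^\sym$. So the minimizers of $I$ are the centered semicircle laws whose variance $t$ comes from a minimizer of
\[ \Theta(s,t)=J(s,t)+\frac14\log\frac{s+t}{2t}=\frac14\log2+\chi(t)+\chi(s-t)-g(s,t),\qquad0<t<s. \]
The second expression follows from \eqref{Jg}.

By Lemma \ref{lip}, minimizers of $\Theta$ exist and lie within $C\eps$ of $(1,\frac12)$. To prove uniqueness, let
\[ \Lambda(\alpha,\beta)=\log\iint e^{\alpha(x^2+y^2)+\beta xy}\,d\mu(x)d\mu(y). \]
For $\mu=\gamma$, the tilt with $(\alpha,\beta)=(-\frac16,\frac23)$ is $\gamma_{1,1/2}$. The normalization of $\mu$ gives $|f(x)|\le\eps(1+x^2)$. Thus, near this point, $\Lambda$ converges in $C^2$ to its Gaussian counterpart as $\eps\to0$, uniformly over $\F_\eps$. By the inverse function theorem, every $(s,t)$ in a fixed neighborhood of $(1,\frac12)$ is the pair of moments of such a tilt, which then attains the infimum defining $J$. In this neighborhood, $2J(s,t)$ is the Legendre transform of $\Lambda$ at $(2s,t)$, so the Hessian of $\Theta$ is close to that of $\chi(t)+\chi(s-t)$. Hence $\Theta$ is strictly convex there, and its minimizer is unique.

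Finally, let $\mu\ne\gamma$. Then $\mu$ is not Gaussian, because $f(x)=o(x^2)$. It suffices to find a coupling of two copies of $\mu$ with correlation $\frac12$ and mutual information less than $\frac12\log\frac43$. Indeed, with $s$ the variance of $\mu$, such a coupling gives
\[ I_*\le\Theta(s,s/2)<\tfrac14\log\tfrac43+\tfrac14\log\tfrac32=\tfrac14\log2. \]

Let $\xi$ have law $\mu$, rescaled to variance one. Let $Z$ be the sum of $\xi$ and an independent $N(0,\sigma^2)$ variable, and let $\xi'$ be a conditionally independent copy of $\xi$ given $Z$. The correlation $\E\xi\xi'=\E[\E(\xi|Z)^2]$ moves continuously from $1$ to $0$ as $\sigma$ increases. Choose $\sigma$ so that it equals $\frac12$. Write $h$ for differential entropy and $\mathsf I$ for mutual information. By conditional independence,
\[ \mathsf I(\xi;\xi')=2\,\mathsf I(\xi;Z)-\mathsf I\big((\xi,\xi');Z\big)=h(Z)+h(Z|\xi,\xi')-\log(2\pi e\sigma^2). \]
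The variable $Z$ is not Gaussian and has variance $1+\sigma^2$. The variable $Z-\frac23(\xi+\xi')$ has variance $\sigma^2-\frac13$. Since Gaussian laws are the only maximizers of entropy at given variance,
\[ \mathsf I(\xi;\xi')<\frac12\log\Big[\big(1+\sigma^{-2}\big)\big(1-\tfrac13\sigma^{-2}\big)\Big]\le\frac12\log\frac43. \qedhere \]
\end{proof}

\section{Symmetric matrices}\label{sec-sym}

\begin{proof}[Proof of Theorem \ref{wigner}]
In this proof, $G_n$ and $g$ are defined with $f/2$ in place of $f$, since each off-diagonal entry occurs twice. Thus
\[ g(m,m)=\frac12\sup\Big\{\int f\,d\rho-H\big(\rho\,|\,N(0,m)\big):\int x^2d\rho=m\Big\}, \]
and the computation leading to \eqref{Jg} gives $I^\sym=I_\gamma^\sym-g(m,m)$.

(a) The Gaussian model is orthogonally invariant. By the argument for \eqref{diag}, the density of the spectrum with respect to the Gaussian one is
\begin{equation}\label{symdens}
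\exp\big(n^2G_n(A)+o(n^2)(1+M(L_n^\sym))\big),
\end{equation}
where $A$ is the diagonal matrix of eigenvalues. Theorem \ref{orbit} with $K=20R$ then gives Proposition \ref{density} with $\Psi=g(m,m)$. Section \ref{sec-rate} applies without change.

(b) We produce a non-Gaussian distribution of entries cheaply, by using a matrix of small rank.

Let $S$ be the supremum of $\int f\,d\rho$ over laws with $\int x^2d\rho=1$. We claim that $2g(1,1)<S$. Otherwise there are such laws $\rho_k$ with $H(\rho_k|\gamma)\to0$ and $\int f\,d\rho_k\to S$. Since $f(x)=o(x^2)$, this forces $\int f\,d\gamma=S$. Perturbing the density of $\gamma$ by bounded functions orthogonal to $1$ and $x^2$ then shows that $f$ is a linear combination of $1$ and $x^2$. Hence $\mu=\gamma$, a contradiction. By symmetrization, truncation and rescaling, we obtain a compactly supported symmetric law $\rho_0$ of variance one with $\int f\,d\rho_0>2g(1,1)$.

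Fix an integer $k$. Take a typical realization of a Wigner matrix of size $\lfloor n/k\rfloor$ with entry law $\rho_0$. Replace each entry by a constant $k\times k$ block, pad with zeros, and divide by $\sqrt n$. The resulting matrix $A_n$ has rank at most $n/k$, and the empirical law of the entries of $\sqrt nA_n$ tends to $\rho_0$. By Wigner's theorem, its spectral measure converges in the quadratic Wasserstein distance $W_2$ to $(1-\frac1k)\delta_0+\frac1k\sigma_k$, where $\sigma_k$ is the centered semicircle law of variance $k$. This limit has variance one.

For $0<\eta<1$, the matrices of rank at most $n/k$ with $|A|\le2\sqrt n$ can be covered by $(C/\eta)^{3n^2/k}$ balls of radius $\eta\sqrt n/2$ \cite[Lemma 3.1]{CP}. As $SO(n)$ acts transitively and isometrically on the orbit of $A_n$, the set $\{U:|UA_nU^\top-A_n|\le\eta\sqrt n\}$ has Haar measure at least $(C/\eta)^{-3n^2/k}$. Moreover,
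\begin{equation}\label{lipV}
\sum_{i,j}\big|f(\sqrt nX_{ij})-f(\sqrt nX'_{ij})\big|\le\eps n\,|X-X'|\,(|X|+|X'|).
\end{equation}
Choosing $\eta$ small and then $k$ large, we obtain
\[ \liminf_{n\to\infty}G_n(A_n)\ge\frac12\int f\,d\rho_0-C\eta-\frac3k\log\frac C\eta\ge g(1,1)+3\theta \]
for some $\theta>0$.

For symmetric $A$, the value $G_n(A)$ depends only on the spectral measure. By \eqref{lipV}, this dependence is Lipschitz in $W_2$ on sets of bounded second moment, uniformly in $n$. Let $\nu$ be the convolution of the limit above with the uniform law on a sufficiently short interval about $0$. Then $I_\gamma^\sym(\nu)<\infty$, and its variance satisfies $g(m,m)\le g(1,1)+\theta$. Also, for large $n$, we have $G_n\ge g(1,1)+2\theta$ on all spectra in a fixed $W_2$-neighborhood of $\nu$. By \eqref{w2} and \eqref{symdens}, every weak neighborhood of $\nu$ has probability at least
\[ \exp\big(-n^2(I^\sym(\nu)-\theta+o(1))\big). \]
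Since $I^\sym$ is lower semicontinuous, the large deviation upper bound with rate $I^\sym$ fails on a small closed ball about $\nu$.
\end{proof}

\section{Appendix: The Bakry--\'Emery criterion}

The Ricci curvature of $SO(n)$ in the Hilbert--Schmidt metric is $(n-2)/4$ \cite[Appendix F]{AGZ}. In the metric of Section \ref{sec-conc} it is $(n-2)/(4n)$, which is at least $3/16$ for $n\ge8$. Under the hypothesis below, the criterion of \cite{BE} therefore gives a logarithmic Sobolev inequality with curvature constant $1/8$. The first conclusion is Herbst's bound \cite[Section 4.4]{AGZ}, and the second is the moment inequality of Aida and Stroock \cite{AS}.

\begin{theorem}\label{BE}
Let $n\ge8$, and let $h$ be a smooth function on $SO(n)$ with $\partial_\Omega^2h\le|\Omega|^2/16$ for all antisymmetric $\Omega$. Let $\wt Q$ be the probability measure proportional to $e^hdU$. If $w$ is $\ell$-Lipschitz and $r>0$, then
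\begin{equation}\label{herbst}
\wt Q\big(w-\E_{\wt Q}w>r\big)\le e^{-r^2/(16\ell^2)}.
\end{equation}
If $w$ is smooth and $p\ge2$, then
\begin{equation}\label{moments}
\|w-\E_{\wt Q}w\|_{L^p(\wt Q)}\le C\sqrt p\,\|\nabla w\|_{L^p(\wt Q)}.
\end{equation}
\end{theorem}

Both inequalities are preserved under uniform limits of $h$, since the densities then converge uniformly.

\begin{thebibliography}{CKPR95}

\bibitem[AS94]{AS} S. Aida, D. Stroock, Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \emph{Math. Res. Lett.} {\bf 1} (1994), pp. 75--86.

\bibitem[AGZ10]{AGZ} G. W. Anderson, A. Guionnet, O. Zeitouni, \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.

\bibitem[Au24]{Au} F. Augeri, Large deviations of the empirical spectral measure of supercritical sparse Wigner matrices. arXiv:2401.11925.

\bibitem[B\'E85]{BE} D. Bakry, M. \'Emery, Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. 1123, Springer, 1985, pp. 177--206.

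\bibitem[BAG97]{BAG} G. Ben Arous, A. Guionnet, Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} {\bf 108} (1997), pp. 517--542.

\bibitem[BAZ98]{BAZ} G. Ben Arous, O. Zeitouni, Large deviations from the circular law. \emph{ESAIM Probab. Statist.} {\bf 2} (1998), pp. 123--134.

\bibitem[BC14]{BC} C. Bordenave, P. Caputo, A large deviation principle for Wigner matrices without Gaussian tails. \emph{Ann. Probab.} {\bf 42} (2014), pp. 2454--2496.

\bibitem[BZ16]{BZ} R. Butez, O. Zeitouni, Universal large deviations for Kac polynomials. arXiv:1607.02392.

\bibitem[CP11]{CP} E. J. Cand\`es, Y. Plan, Tight oracle inequalities for low-rank matrix recovery from a minimal number of noisy random measurements. \emph{IEEE Trans. Inform. Theory} {\bf 57} (2011), pp. 2342--2359.

\bibitem[Ch09]{Ch} S. Chatterjee, Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} {\bf 143} (2009), pp. 1--40.

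\bibitem[CGM09]{CGM} B. Collins, A. Guionnet, \'E. Maurel-Segala, Asymptotics of unitary and orthogonal matrix integrals. \emph{Adv. Math.} {\bf 222} (2009), pp. 172--215.

\bibitem[CDG23]{CDG} N. A. Cook, R. Ducatez, A. Guionnet, Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.

\bibitem[CKPR95]{CKPR} L. F. Cugliandolo, J. Kurchan, G. Parisi, F. Ritort, Matrix models as solvable glass models. \emph{Phys. Rev. Lett.} {\bf 74} (1995), pp. 1012--1015.

\bibitem[DZ98]{DZ} A. Dembo, O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, 1998.

\bibitem[Ed97]{Ed} A. Edelman, The probability that a random real Gaussian matrix has $k$ real eigenvalues, related distributions, and the circular law. \emph{J. Multivariate Anal.} {\bf 60} (1997), pp. 203--232.

\bibitem[GhZ13]{GhZ} S. Ghosh, O. Zeitouni, Large deviations for zeros of random polynomials with i.i.d.\ exponential coefficients. arXiv:1312.6195.

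\bibitem[Gu22]{Gu} A. Guionnet, Rare events in random matrix theory. \emph{Proc. Int. Cong. Math. 2022}, Vol. 2, pp. 1008--1052.

\bibitem[GH20]{GH} A. Guionnet, J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} {\bf 48} (2020), no. 3.

\bibitem[GuZ00]{GuZ} A. Guionnet, O. Zeitouni, Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} {\bf 5} (2000), pp. 119--136.

\bibitem[Ha26]{Han} Y. Han, Large deviations of the spectral radius of iid subgaussian random matrices. arXiv:2610.05498.

\bibitem[MPV87]{MPV} M. M\'ezard, G. Parisi, M. A. Virasoro, \emph{Spin Glass Theory and Beyond}. World Scientific, 1987.

\bibitem[TV10]{TV} T. Tao, V. Vu, Random matrices: universality of ESDs and the circular law (with an appendix by M. Krishnapur). \emph{Ann. Probab.} {\bf 38} (2010), pp. 2023--2065.

\bibitem[ZZ10]{ZZ} O. Zeitouni, S. Zelditch, Large deviations of empirical measures of zeros of random polynomials. \emph{Int. Math. Res. Not. IMRN} (2010), no. 20, pp. 3935--3992.

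\end{thebibliography}
\end{document}
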